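\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathsf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}

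\title{Sparse Signed Expansions of CNFs and\\
Sharper Constant-Depth Circuit Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For four decades, the best lower bound for an explicit function against
depth-$d$ AND/OR circuits was H\aa stad's $2^{\Omega(n^{1/(d-1)})}$.
Following OpenAI (2026) and Chukhin (2026), Li and Zhong (2026) raised it to
$2^{\Omega_d((n\log n)^{1/(d-1)})}$. Their main technical theorem splits a
width-$k$ CNF into pieces with short descriptions. The pieces can have many
clauses and come with no fast algorithm, and they leave open whether
$2^{O(k)}n$ clauses per piece suffice.

We show that this many clauses suffice when pieces may be subtracted as well
as added. Every width-$k$ CNF is an exact signed sum of $2^{\eps n}$ CNFs with
$O(\eps^{-1}\log\eps^{-1})^k\,n$ clauses each, and the sum can be found in time
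$2^{O(\eps n)}$ up to polynomial factors. The classical sparsification lemma
gives $(k/\eps)^{O(k)}n$ clauses.

The same expansion sharpens the Li--Zhong lower bound. Inverse trace needs
size $2^{0.16\sqrt{n\log n}}$ at depth three, and size
$2^{(n\log n)^{1/(d-1)}/16}$ simultaneously for all
$3\le d\le\log n/(3\log\log n)$. It also counts the solutions of a width-$k$
CNF with savings $2^{\Omega(n\log k/k)}$ over exhaustive search when
$k\ge(\log n)^2$. For fixed $d$ we improve the constant in the exponent of the
lower bound, not its order of growth. We prove that no family of test functions
avoids an exponential dependence on the width, so a better decomposition of
this kind cannot change that order.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Constant-depth circuits with unbounded fan-in are one of the few models in
which explicit functions are known to be exponentially hard.
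H\aa stad~\cite{Has89} proved that parity needs depth-$d$ circuits of size
$2^{\Omega(n^{1/(d-1)})}$. Larger exponents matter beyond this model: by
Valiant's depth reduction~\cite{Val77}, a bound of $2^{\omega(n/\log\log n)}$
at depth three would rule out linear-size circuits of logarithmic depth. Until
this year, progress at depth three concerned the constant in front of
$\sqrt n$, which Paturi, Pudl\'ak, Saks, and Zane~\cite{PPSZ05} brought to
$1.282$.

OpenAI~\cite{Ope26} then obtained $2^{\omega(\sqrt n)}$ at depth three.
Chukhin~\cite{Chu26a} obtained
$2^{\Omega_d((n\log n/\log\log n)^{1/(d-1)})}$ at each fixed depth, and Li and
Zhong~\cite{LZ26} reached
\begin{equation}
2^{\Omega_d((n\log n)^{1/(d-1)})}.
\label{eq:previous}
\end{equation}

The last two bounds differ in how they describe CNFs. The sparsification lemma
of Impagliazzo, Paturi, and Zane~\cite{IPZ01}, as refined by Calabro,
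Impagliazzo, and Paturi~\cite{CIP06} and made disjoint by Dell et
al.~\cite{DHMTW14}, splits a width-$k$ CNF into $2^{\eps n}$ pieces with
$(k/\eps)^{O(k)}n$ clauses. The factor $k^{O(k)}$ causes the $\log\log n$ in
Chukhin's bound. Li and Zhong avoid it by describing each piece with a list of
satisfying assignments. They bound neither the number of clauses nor the
running time, and they note that algorithmic sparsification with $2^{O(k)}n$
clauses stays open. The same gap between short descriptions and explicit
clauses appears in Gheorghiu's learning algorithms~\cite[Section 11]{Ghe26}.

This paper solves that problem for signed sums, which is the form that lower
bounds and counting algorithms need, and uses the solution to sharpen
Eqn.~\eqref{eq:previous}.

\subsection{Results}
Circuits have unbounded-fan-in AND and OR gates, and negations occur only on
inputs. We write $\size_d(F)$ for the least number of gates in a circuit of
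depth at most $d$ computing $F$. Clauses and CNFs are identified with their
$\{0,1\}$-valued indicators. We use $\log$ for base two and $\ln$ for base $e$.

\paragraph{Worst-case hardness.}
Identify $\bits^n$ with $\F_{2^n}$ through any binary basis. The inverse trace
is $I_n(x)=\Tr(x^{-1})$, with $I_n(0)=0$. An irreducible binary polynomial of
degree $n$ can be found in deterministic polynomial time~\cite{Sho90}, so this
gives a family in $\mathsf P$ at every input length.

\begin{theorem}[Worst-case lower bounds]
\label{thm:worst}
For all sufficiently large $n$, we have
$\size_3(I_n)>2^{0.16\sqrt{n\log n}}$, and
\[
\size_d(I_n)>2^{\frac1{16}(n\log n)^{1/(d-1)}}
\qquad\text{for every }\ 3\le d\le\frac{\log n}{3\log\log n}.
\]
\end{theorem}

Eqn.~\eqref{eq:previous} is stated for fixed $d$, with a constant depending on
$d$. The parameters in~\cite{LZ26}, which were not optimized, give a constant of
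roughly $2^{-12}$ or less at depth three. Our constants are absolute. In
particular, the exponent exceeds H\aa stad's by an unbounded factor at every
depth $d=o(\log\log n)$.

\paragraph{Sparsification.}
The next theorem supplies the clause bound and the algorithm that are missing
from the point-list decomposition of~\cite{LZ26}.

\begin{theorem}[Signed sparsification]
\label{thm:sparse}
Let $\eps\in\{1/4,1/8,\ldots\}$ and $K=512\,\eps^{-1}\log(1/\eps)$. Every CNF
$H$ of width at most $k\le n$, with $n$ variables and $N$ clauses, satisfies a
pointwise identity
\[
H=\sum_{i=1}^R\pm H_i,\qquad R\le2^{\eps n},
\]
where each $H_i$ is a conjunction of at most $\eps n$ literals and at most
$\eps K^kn$ clauses of $H$. A deterministic algorithm finds the identity in
time $2^{4\eps n}\poly(n,N,\log(1/\eps))$.
\end{theorem}

The pieces $H_i$ need not be subsets of $H$. For disjoint unions we improve the
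point lists themselves: Theorem~\ref{thm:lists} replaces the factor $2^{Cb}$ in
the list length of~\cite[Theorem 2.1]{LZ26} by $(6C)^b$, with the same number
of pieces.

\paragraph{Counting satisfying assignments.}
Because the expansion can be computed, the logarithmic gain in the lower bound
has an algorithmic counterpart.

\begin{theorem}[Counting and satisfiability]
\label{thm:count}
There are constants $c,c'>0$ and zero-error randomized algorithms for the
following tasks.
\begin{enumerate}
\item Let $(\log n)^2\le k\le n$. Given a CNF with $n$ variables and $N$
clauses, at most $2^{k/2}$ of them wider than $k$, count its satisfying
assignments in expected time $2^{n-cn\log k/k}\poly(n,N)$.
\item Decide whether an OR--AND--OR circuit of size at most
$2^{c'\sqrt{n\log n}}$ is satisfiable, in expected time
$O(2^{n-\sqrt{n\log n}})$.
\end{enumerate}
\end{theorem}

To our knowledge, earlier worst-case algorithms save only a factor
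$2^{O(n/k)}$ in this range~\cite{PPSZ05,Sch05,IMP12}. Savings of
$2^{\Omega(n\log k/k)}$ and more were known for deciding random
formulas~\cite{VW19,LY20}. The $2^{o(n)}$-time counting algorithms announced in
October 2026 (see~\cite[Section 1]{Chu26b}) concern much smaller widths.

\paragraph{A limit for all decompositions.}
The natural goal is a bound of $2^{n^{1/2+\Omega(1)}}$ at depth three. We do
not reach it, or even $2^{\omega(\sqrt{n\log n})}$. The next theorem shows that
the route taken so far, describing narrow CNFs more compactly, is exhausted. Li
and Zhong proved such a limit for point lists. Ours allows arbitrary bounded
functions as pieces.

\begin{theorem}[Exponential dependence on width is necessary]
\label{thm:limit}
There is a constant $k_0$ such that the following holds for $k_0\le k\le n$.
Let $\mathcal D$ be any family of at most $2^{n2^{k/50}}$ functions from
$\bits^n$ to $[-1,1]$. Then there is a width-$k$ CNF $H$ such that every
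identity $H=\sum_{G\in\mathcal D}c_GG$ has $\sum_G|c_G|>2^{n/1000}$.
\end{theorem}

\subsection{Proof Overview}
\paragraph{The structural theorem.}
Theorems~\ref{thm:worst}, \ref{thm:sparse}, and~\ref{thm:count} come from one
construction. A $p$-random restriction leaves each variable free with
probability $p$ and gives the others independent fair values. For a CNF $H$ and
each restriction $\rho$, we write $H_\rho$ as a signed sum of CNFs. A summand
with $L$ clauses has weight $(1+\delta)^L$, and $W(\rho)$ is the total weight.
Thus $W(\rho)\le2^s$ means that there are at most $2^s$ summands, each with at
most $s/\delta$ clauses.

\begin{theorem}[Sparse expansion, informal form]
\label{thm:informal}
For a width-$k$ CNF and a $p$-random restriction $\rho$, the choice
$\delta=\bigl(\frac{1-p}{1+p}\bigr)^{2k}$ gives $\E\sqrt{W(\rho)}\le1$.
\end{theorem}

For small $p$ we have $1/\delta\approx e^{4pk}$, so $pk$ can be logarithmic in
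$n$. This one step replaces both the width reduction and the point lists
in~\cite{LZ26}, which accounts for the better constants. For $p$ close to one,
the restriction that fixes nothing has probability $p^n$. Its weight is
therefore at most $p^{-2n}$, and this is sparsification.

\paragraph{Why the square root helps.}
Add the clauses one at a time. A new clause $D$ can be multiplied into all
current summands, which raises the weight $W$ by $\delta W$. Alternatively, we
can subtract the current expansion of the subcube where $D$ fails, which raises
$W$ by the weight $W'$ of that expansion. We take the cheaper option. Since a
minimum is at most a geometric mean, the increase in $\sqrt W$ is at most
\[
\frac{\min\{\delta W,W'\}}{2\sqrt W}\le\frac{\sqrt\delta}{2}\sqrt{W'}.
\]
The right side no longer involves $W$. The restriction that falsifies $D$ loses
its entire contribution $\sqrt{W'}$ at this step. For small $\delta$, that loss
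pays for the increases at all restrictions lying above it.

Charging a subtraction to the falsifying restriction is the idea behind
Chukhin's expected-mass lemma~\cite{Chu26a}, reproduced
in~\cite[Lemma 3.1]{LZ26}, which builds on the signed expansion
of~\cite{Ope26}. A related encoding is used by Lovett, Wu, and
Zhang~\cite{LWZ20} to count the terms that survive a mild restriction. The new
ingredients here are the exponential weight on the clause count, the choice
between the two operations, and the fractional moment.

\paragraph{Organization and dependencies.}
Section~\ref{sec:expansion} proves the structural theorem, and
Section~\ref{sec:sparse} derives sparsification.
Sections~\ref{sec:inverse} and~\ref{sec:worst} prove the lower bounds.
Section~\ref{sec:count} gives the algorithms, Section~\ref{sec:limits} proves
Theorem~\ref{thm:limit}, and Appendix~\ref{app:lists} shortens the point lists.
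Apart from standard tail bounds, the proofs quote two results: the switching
lemma and a moment bound for inverse trace from~\cite{LZ26}. Both are stated
where they are needed.

\section{An exact signed expansion by sparse CNFs}
\label{sec:expansion}
Let $H=D_1\wedge\cdots\wedge D_N$, where no clause mentions a variable twice.
For a restriction $\rho$, let $|\rho|$ be the number of fixed variables and let
$\ind_\rho$ indicate its subcube. A clause $D$ is \emph{open} under $\rho$ if
$\rho$ neither satisfies nor falsifies it. In that case $\rho^D$ denotes the
extension of $\rho$ that sets the remaining literals of $D$ to false.

Fix parameters $0<\delta\le1$, $\omega>0$, and an integer $w\ge1$. A
\emph{term over $\rho$} is an expression
\[
\pm\ind_\sigma\prod_{i\in J}D_i,
\qquad\text{with weight}\qquad
\omega^{|\sigma|-|\rho|}(1+\delta)^{|J|},
\]
where $\sigma$ extends $\rho$ and each $D_i$ with $i\in J$ has at most $w$
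variables free under $\sigma$. Its \emph{length} is $|J|$. We record two facts.
First, since $\delta\le1$,
\begin{equation}
(1+\delta)^{|J|}\ge2^{\delta|J|}.
\label{eq:length}
\end{equation}
Second, fix a set of $v$ free variables. As $H$ and the fixed values vary, the
nonzero terms of length at most $L$ define, up to sign, at most
\begin{equation}
3^v(2v+1)^{wL}
\label{eq:term-count}
\end{equation}
functions of these variables. Indeed, it suffices to record $\sigma$ on the $v$
variables and to fill $wL$ slots with literals or blanks.

For $0\le i\le N$ and every $\rho$, we define a list $\cE_i(\rho)$ of terms
over $\rho$, with total weight $W_i(\rho)$. The list $\cE_0(\rho)$ consists of
$\ind_\rho$. For $i\ge1$, put $D=D_i$ and proceed as follows.
\begin{enumerate}
\item If $\rho$ satisfies $D$, let $\cE_i(\rho)=\cE_{i-1}(\rho)$.
\item If $\rho$ falsifies $D$, let $\cE_i(\rho)$ be empty.
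\item If $D$ is open with $j$ free variables, put $W=W_{i-1}(\rho)$ and
$W'=\omega^jW_{i-1}(\rho^D)$.
\begin{itemize}
\item If $j\le w$ and $\delta W\le W'$, \emph{keep} $D$: multiply every term of
$\cE_{i-1}(\rho)$ by $D$.
\item Otherwise \emph{subtract}: append to $\cE_{i-1}(\rho)$ the negatives of
the terms of $\cE_{i-1}(\rho^D)$.
\end{itemize}
\end{enumerate}
For an open clause, $\ind_\rho D=\ind_\rho-\ind_{\rho^D}$. By induction, the
terms of $\cE_i(\rho)$ therefore sum to $\ind_\rho D_1\cdots D_i$. In the third
case,
\begin{equation}
W_i(\rho)=
\begin{cases}
W+\min\{\delta W,W'\},&j\le w,\\
W+W',&j>w.
\end{cases}
\label{eq:recurrence}
\end{equation}
We call $\cE_N(\rho)$ the \emph{expansion} of $H_\rho$ and write
$W_H(\rho)=W_N(\rho)$.

\begin{theorem}[Fractional moment of the weight]
\label{thm:moment}
Let $0<\alpha,p<1$, put $z=2p\omega^\alpha/(1-p)$, and let $k\ge1$ be an
integer with
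\begin{equation}
\alpha\delta^{1-\alpha}(1+z)^k+\sum_{j>w}\binom kjz^j\le1.
\label{eq:condition}
\end{equation}
Let $\rho$ be $p$-random. If $H$ has width at most $k$, then
$\E\,W_H(\rho)^\alpha\le1$. If instead $z\le1$ and $H$ has $N'$ clauses wider
than $k$, then
\[
\E\,W_H(\rho)^\alpha\le\exp\Bigl(N'\Bigl(\frac{1+z}2\Bigr)^k\Bigr).
\]
\end{theorem}

\begin{proof}
Put $c_j=\alpha\delta^{1-\alpha}$ for $j\le w$, and $c_j=1$ for $j>w$. We first
show that, when $D=D_i$ is open under $\rho$ with $j$ free variables,
\begin{equation}
W_i(\rho)^\alpha-W_{i-1}(\rho)^\alpha
\le c_j\,\omega^{\alpha j}\,W_{i-1}(\rho^D)^\alpha .
\label{eq:increment}
\end{equation}
For $j>w$ this is the inequality $(W+W')^\alpha\le W^\alpha+(W')^\alpha$. For
$j\le w$, let $y=\min\{\delta W,W'\}$, so that
$y\le(\delta W)^{1-\alpha}(W')^\alpha$. If $W=0$, there is no increase.
Otherwise concavity gives
\[
(W+y)^\alpha-W^\alpha\le\alpha W^{\alpha-1}y
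\le\alpha\delta^{1-\alpha}(W')^\alpha.
\]

For a restriction $\tau$, let $\Prb_\tau$ and $\E_\tau$ refer to extending
$\tau$ by a $p$-random restriction of its free variables. Define
\[
\Phi_i(\tau)=\E_\tau W_i(\rho)^\alpha,\qquad
\Phi_i=\max_\tau\Phi_i(\tau).
\]
Then $\Phi_0=1$. Fix $i\ge1$ and $\tau$, and put $D=D_i$. If $\tau$ satisfies
or falsifies $D$, then $\Phi_i(\tau)\le\Phi_{i-1}(\tau)$. Otherwise $D$ has
$u\ge1$ variables free under $\tau$. The restrictions falsifying $D$ contribute
\[
F=\sum_{\sigma\text{ falsifies }D}\Prb_\tau[\sigma]\,W_{i-1}(\sigma)^\alpha
\]
to $\Phi_{i-1}(\tau)$ and nothing to $\Phi_i(\tau)$.

Fix such a $\sigma$ extending $\tau$. The extensions $\rho$ of $\tau$ with
$\rho^D=\sigma$ arise by freeing a nonempty subset of those $u$ variables.
Freeing $j$ of them multiplies the probability by $(2p/(1-p))^j$. Summing
Eqn.~\eqref{eq:increment} over all such $\rho$ and $\sigma$ gives
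\begin{equation}
\Phi_i(\tau)-\Phi_{i-1}(\tau)
\le F\Bigl(\sum_{j=1}^u\binom ujc_jz^j-1\Bigr).
\label{eq:charge}
\end{equation}
If $u\le k$, the right side is nonpositive by Eqn.~\eqref{eq:condition}. Hence
$\Phi_i\le\Phi_{i-1}$ whenever $D_i$ has width at most $k$, which proves the
first assertion.

If $u>k$, use
$F=(\frac{1-p}2)^u\,\Phi_{i-1}(\tau^D)\le2^{-u}\Phi_{i-1}$ and $c_j\le1$. For
$z\le1$, the right side of Eqn.~\eqref{eq:charge} is at most
$(\frac{1+z}2)^u\Phi_{i-1}\le(\frac{1+z}2)^k\Phi_{i-1}$. Each wide clause thus
multiplies $\Phi$ by at most $1+(\frac{1+z}2)^k$, which proves the second
assertion.
\end{proof}

\paragraph{A small example.}
Take $\omega=1$, $w=2$, and
$H=(y\vee x_1)\wedge\cdots\wedge(y\vee x_r)\wedge(\bar y\vee x_0)$. The first
$r$ clauses are kept, giving weight $(1+\delta)^r$. Falsifying the last clause
sets $y=1$ and satisfies all the others, so $W'=1$. Once
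$\delta(1+\delta)^r>1$, subtraction is cheaper, and the expansion is
$H=\prod_{i=1}^r(y\vee x_i)-y\bar x_0$.

For small $p$ we use the following form of the theorem.

\begin{corollary}
\label{cor:half}
Let $0<\lambda\le k$, and suppose that
\[
\delta\le e^{-2\lambda},\qquad w\ge3\lambda,\qquad
\frac{2p\sqrt\omega}{1-p}\le\frac\lambda k.
\]
If $H$ has at most $2^ke^{-\lambda}$ clauses wider than $k$, then
$\E\sqrt{W_H(\rho)}\le e$ for a $p$-random $\rho$.
\end{corollary}

\begin{proof}
Take $\alpha=1/2$. Then $z\le\lambda/k\le1$ and $(1+z)^k\le e^\lambda$, so the
first summand of Eqn.~\eqref{eq:condition} is at most $1/2$. The second is at
most $2^{-w-1}(1+2z)^k\le2^{-w-1}e^{2\lambda}\le1/2$, because $e^2<8$. Finally,
$N'(\frac{1+z}2)^k\le1$.
\end{proof}

\section{Sparsification with single-exponential density}
\label{sec:sparse}
The construction refers to all $3^n$ restrictions. When $\omega>1$, only those
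that fix few variables have to be examined. Write $*$ for the restriction that
fixes nothing.

\begin{lemma}[Computing a light expansion]
\label{lem:compute}
Let $\omega\ge2$, $1/\delta$, and $B$ be positive integers. Given a CNF $H$
with $v$ variables and $N$ clauses, one can decide whether $W_H(*)\le B$, and
if so output its expansion, in deterministic time
\[
B\,e^{2v/\omega}\poly\bigl(v,N,\log(B\omega/\delta)\bigr).
\]
In that case the expansion has at most $B$ terms. Each has length at most
$(\log B)/\delta$ and fixes at most $\log B$ variables.
\end{lemma}

\begin{proof}
Every term has weight at least one, so the last two sentences follow from the
definition of weight and Eqn.~\eqref{eq:length}.

Put $A_i(\rho)=\omega^{|\rho|}W_i(\rho)$. For an open clause, let
$A=A_{i-1}(\rho)$ and $A'=A_{i-1}(\rho^{D_i})$. By
Eqn.~\eqref{eq:recurrence}, $A_i(\rho)$ equals $A+\min\{\delta A,A'\}$ if
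$j\le w$, and $A+A'$ otherwise. Replace every value larger than $B$ by
$\infty$. The truncated values obey the same recurrence, followed by
truncation. This is clear if $A>B$, if $j>w$, or if neither value is
truncated. In the remaining case $\delta A\le B<A'$, so the minimum and the
decision to keep the clause are unaffected.

If $\rho$ falsifies one of $D_1,\ldots,D_i$, then so do its extensions, and
induction gives $A_i(\rho)=0$. Otherwise $A_i(\rho)\ge\omega^{|\rho|}$. When
$\omega^{|\rho|}>B$, the truncated value can therefore be read off the clauses.
The number of remaining restrictions is at most
\[
\sum_\rho B\omega^{-|\rho|}=B(1+2/\omega)^v\le Be^{2v/\omega}.
\]
Tabulate their values in order of increasing $i$. Each finite entry is an
integer multiple of $\delta^N$ of size at most $B$, so exact arithmetic takes
polynomial time.

If $A_N(*)$ is finite, follow the recorded decisions backwards and skip zero
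entries. Every entry reached is finite and produces at least one term. Listing
the terms thus visits $O(BN)$ entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Write $\eps=2^{-a}$ with $a\ge2$, and set
\[
\alpha=1/a,\qquad p=2^{-\alpha\eps},\qquad \omega=1/\eps,\qquad
\delta=K^{-k},\qquad w=k.
\]
Then $\omega^\alpha=2$ and $1-p\ge\alpha\eps/2$, so
$1+z=(1+3p)/(1-p)\le8a/\eps$. For $a\ge2$ we have
$\log(8a/\eps)=3+\log a+a\le6(a-1)$. Hence
\[
(8a/\eps)^{1/(1-\alpha)}=(8a/\eps)\,(8a/\eps)^{1/(a-1)}\le512a/\eps=K,
\]
and Eqn.~\eqref{eq:condition} holds. A $p$-random restriction equals $*$ with
probability $p^n$. Theorem~\ref{thm:moment} therefore gives
\[
W_H(*)\le p^{-n/\alpha}=2^{\eps n}.
\]
So the expansion has at most $2^{\eps n}$ terms. Each fixes at most $\eps n$
variables and, by Eqn.~\eqref{eq:length}, has length at most $\eps K^kn$.
Lemma~\ref{lem:compute} with $B=2^{\ceil{\eps n}}$ finds the terms, and
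$Be^{2\eps n}\le2^{4\eps n+1}$.
\end{proof}

\section{Inverse trace against every short term}
\label{sec:inverse}
Let $f=(-1)^{I_n}$. Inversion is a permutation and the trace is balanced, so
$\E f=0$. The following consequence of the Weil bound is the case of
codimension zero in~\cite[Lemma 4.2]{LZ26}, with $(2t-1)!!$ bounded by
$(2t)^t$.

\begin{lemma}[Moments under translation, Li and Zhong~\cite{LZ26}]
\label{lem:weil}
Let $R$ be a set of $v$ coordinates, and regard $\bits^R$ as a subspace of
$\F_{2^n}$. Let $J:\bits^R\to\bits$ have mean $\mu$. For every integer
$t\ge1$,
\[
\E_{A\in\F_{2^n}}\bigl|\E_{y\in\bits^R}f(A+y)J(y)\bigr|^{2t}
\le(2t\mu2^{-v})^t+16t\,2^{-n/2}\mu^{2t}.
\]
\end{lemma}

In this section and the next, fix
\begin{equation}
\eta=\frac1{1000},\quad \lambda=\frac{1-\eta}4\ln n,\quad
\delta=e^{-2\lambda}=n^{-(1-\eta)/2},\quad w=\ceil{3\lambda},\quad
\omega=2^{-1/2}.
\label{eq:parameters}
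\end{equation}
The choice of $\omega$ reflects square-root cancellation: fixing one more
variable improves the correlation bound for a term by a factor $\sqrt2$.

\begin{proposition}[Correlation is bounded by weight]
\label{prop:inverse}
Let $R$ be a set of $v$ coordinates, where
$(\log n)^2\le v\le\sqrt n\log n$. With probability $1-2^{-\Omega(n)}$, a
uniform assignment $\rho$ to the other coordinates has the following property.
For every CNF and every term $G$ over $\rho$,
\begin{equation}
|\E[f_\rho G]|\le\beta\cdot\operatorname{weight}(G),
\qquad\beta=2^{-(1-\eta)v/2},
\label{eq:good}
\end{equation}
where the expectation is over $\bits^R$.
\end{proposition}

\begin{proof}
Put $L=\ceil{v/\delta}$, and let $\mathcal J$ be the family of nonzero
indicators on $\bits^R$ defined by terms of length at most $L$. Since
$L=O(n^{1-\eta/2}\log n)$, Eqn.~\eqref{eq:term-count} gives
$|\mathcal J|=2^{o(n)}$.

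Let $t=\floor{n/(4v)}$. For large $n$ we have $t\ge n/(8v)$ and
$2t\le n\le2^{\eta v/2}$. For $J\in\mathcal J$ of mean $\mu$, Markov's
inequality and Lemma~\ref{lem:weil} give
\[
\Prb_A\bigl[|\E_yf(A+y)J(y)|>\beta\sqrt\mu\bigr]
\le(2t2^{-\eta v})^t+16t\,2^{vt-n/2}
\le2^{-\eta n/16}+4n2^{-n/4}.
\]
With probability $1-2^{-\Omega(n)}$, none of these events occurs. The family
$\mathcal J$ is invariant under translations of $\bits^R$, so whether this
happens depends only on the part $\rho$ of $A$ outside $R$. For such a $\rho$,
every $J\in\mathcal J$ satisfies $|\E[f_\rho J]|\le\beta\sqrt{\E J}$.

Now let $G$ be a term that fixes $j$ variables of $R$. Its support has density
at most $2^{-j}=\omega^{2j}$. If its length is at most $L$, then
$|\E[f_\rho G]|\le\beta\omega^j$, which implies Eqn.~\eqref{eq:good}. If its
length exceeds $L$, then its weight is at least $\omega^j2^v$ by
Eqn.~\eqref{eq:length}, and the trivial bound $|\E[f_\rho G]|\le2^{-j}$
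suffices.
\end{proof}

\section{Worst-case hardness with absolute constants}
\label{sec:worst}
We follow the covering argument of~\cite{Ope26,Chu26a,LZ26}, with the
fractional moment in place of expected coefficient mass.

\begin{lemma}[Size of a cover by CNFs]
\label{lem:cover}
Let $F$ be $I_n$ or its complement, let $0<q\le1$, and let $k\ge\lambda$ be an
integer. Suppose that, with probability at least $3/4$ over a $q$-random
restriction $\phi$, the function $F_\phi$ is an OR of at most $T$ CNFs, each
with at most $2^ke^{-\lambda}$ clauses wider than $k$. Define $p$ and $m$ by
\[
\frac{2^{3/4}p}{1-p}=\frac\lambda k,\qquad m=nqp.
\]
If $2(\log n)^2\le m\le\frac12\sqrt n\log n$ and $n$ is sufficiently large,
then $\log T\ge(1-\eta)^2m/4-5$.
\end{lemma}

\begin{proof}
After $\phi$, apply an independent $p$-random restriction $\rho$ to the free
variables. The composition is $qp$-random. Call it \emph{good} if it leaves
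between $(1-\eta)m$ and $2m$ variables free and satisfies
Eqn.~\eqref{eq:good}. By the Chernoff bound and
Proposition~\ref{prop:inverse}, it is good with probability $1-o(1)$. Put
$\beta_*=2^{-(1-\eta)^2m/2}$.

Fix a $\phi$ for which the cover exists, and choose the cover before drawing
$\rho$. Let $H$ be one of its CNFs. The function $f_\phi$ is constant on the
satisfying assignments of $H$. If $\phi\rho$ is good, summing
Eqn.~\eqref{eq:good} over the expansion of $H_\rho$ gives
\[
\E[H_\rho]=|\E[f_{\phi\rho}H_\rho]|
\le\min\{1,\beta_*W_H(\rho)\}\le\sqrt{\beta_*W_H(\rho)}.
\]
Since $2\sqrt\omega=2^{3/4}$, Corollary~\ref{cor:half} bounds the expectation
of the right side over $\rho$ by $e\sqrt{\beta_*}$. Sum over the cover, and
bound the density of $F_{\phi\rho}$ by one whenever the cover does not exist or
$\phi\rho$ is not good. This yields
\[
\frac12=\E F\le\frac14+o(1)+eT\sqrt{\beta_*}.
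\]
Hence $T\sqrt{\beta_*}\ge1/32$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Suppose that a circuit with at most $2^\ell$ gates computes $I_n$, where $\ell$
is specified below. By De Morgan's laws, a circuit of the same size and depth
with an OR output computes $I_n$ or its complement. In both cases below we
apply Lemma~\ref{lem:cover} with $T=2^\ell+2n\le2^{\ell+1}$, and we check that
$4.02\,\ell\le m\le5\ell$. This puts $m$ in the required range. The lemma then
gives
\[
\ell+1\ge(1-\eta)^2\cdot1.005\,\ell-5\ge1.002\,\ell-5,
\]
which is false for large $n$. In both cases $\lambda/k\to0$, so
\begin{equation}
m=(1+o(1))\,\gamma\,\frac{qn\log n}k,\qquad
\gamma=(1-\eta)2^{-11/4}\ln2=0.10293\ldots.
\label{eq:m}
\end{equation}

\emph{Depth three.}
Take $\ell=0.16\sqrt{n\log n}$, $q=1$, and $k=\ceil{\ell+\log n}$. After
adjacent gates of the same type are merged, the circuit is an OR of at most $T$
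CNFs. Each has at most $2^\ell\le2^ke^{-\lambda}$ clauses that are not single
literals. By Eqn.~\eqref{eq:m}, the ratio $m/\ell$ tends to
$\gamma/0.16^2=4.0208\ldots$, as required.

\emph{Depth at least four.}
Take
\[
\ell=\frac1{10}\Bigl(\frac{n\log n}4\Bigr)^{1/(d-1)},\qquad
k=\ceil\ell+2,\qquad q=\frac1{10}\,(10k)^{-(d-3)}.
\]
Since $10\cdot4^{1/3}<16$ and $d\le\log n/(3\log\log n)$, we have
$\ell\ge\frac1{16}(n\log n)^{1/(d-1)}\ge(\log n)^3/16$.

H\aa stad's switching lemma~\cite{Has89} states that, under an $r$-random
restriction, a CNF or DNF of width $u$ has decision-tree depth more than $k$
with probability at most $(5ru)^k$. Let the height of a gate be the largest
number of gates on a path from an input to it. Draw $\phi$ in $d-2$ stages,
with rate $1/10$ in the first and $1/(10k)$ in each later one. Gates of height
one have width one. If all gates of height below $h$ have decision trees of
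depth at most $k$, then each gate of height $h$ is a CNF or DNF of width at
most $k$. At stage $h$, each gate of height $h$ therefore acquires such a tree
except with probability $2^{-k}$. The total failure probability is at most
$2^{\ell-k}\le1/4$.

On success, every gate of height at most $d-2$ is a width-$k$ CNF, and so is
every AND gate of height $d-1$. Replace each OR gate of height $d-1$ that feeds
the output by its inputs. The output is now an OR of at most $T$ width-$k$
CNFs. Since $d/\ell\to0$ uniformly in the stated range,
\[
\frac kq=(10k)^{d-2}=(1+o(1))(10\ell)^{d-2}
=(1+o(1))\frac{n\log n}{40\ell}.
\]
By Eqn.~\eqref{eq:m}, the ratio $m/\ell$ tends uniformly to
$40\gamma=4.117\ldots$, as required.
\end{proof}

\section{Counting satisfying assignments of wide CNFs}
\label{sec:count}
The lower bound takes a union bound over $2^{o(n)}$ short terms. The algorithm
instead counts the solutions of all these terms in advance and looks them up,
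in the manner of the Four Russians method. We work on a random-access machine.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume that $n$ is large. For the first part, set
\[
b=\floor{\frac{\log k}{12}},\quad \delta=8^{-b},\quad w=3b,\quad \omega=64,
\quad p=\frac b{32k},\quad m=pn,\quad B=2^{\ceil{m/4}}.
\]
We have $2p\sqrt\omega/(1-p)\le32p=b/k$ and $2^{k/2}\le2^ke^{-b}$. Thus
Corollary~\ref{cor:half} applies with $\lambda=b$. The algorithm has three
steps.
\begin{enumerate}
\item Put each coordinate in a set $R$ independently with probability $p$.
Repeat until $v=|R|$ lies in $[m/2,2m]$.
\item For every possible term on $R$ of length at most $L=(\log B)/\delta$,
count its satisfying assignments by exhaustive search and store the result.
\item For each assignment $\rho$ outside $R$, apply Lemma~\ref{lem:compute} to
$H_\rho$. If $W_H(\rho)\le B$, add up the stored counts of the terms with their
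signs. Otherwise count the solutions of $H_\rho$ by exhaustive search.
\end{enumerate}
The sum of the results over $\rho$ is the exact number of solutions of $H$. We
bound the running time up to factors $\poly(n,N)$.

Since $m\ge b/32\to\infty$, each attempt in the first step succeeds with
probability at least $1/2$. By Eqn.~\eqref{eq:term-count}, the logarithm of the
time for the second step is
\[
O\bigl(m\,8^b\,b\log n\bigr)=O\bigl(n\,b^2k^{-3/4}\log n\bigr)=o(n),
\]
where we used $8^b\le k^{1/4}$ and $\log n\le\sqrt k$. In the third step, the
calls to Lemma~\ref{lem:compute} and the lookups cost
\[
2^{n-v}Be^{2v/64}\le2^{n-m/2}\cdot2^{m/4+1}\cdot e^{m/16}=O(2^{n-m/8}).
\]
Conditioning on $|R|$ at most doubles the expectation in
Corollary~\ref{cor:half}. By Markov's inequality, the expected fraction of
assignments with $W_H(\rho)>B$ is at most $2e/\sqrt B$. Exhaustive search on
these costs $O(2^{n-m/8})$ in expectation. Since $m=\Theta(n\log k/k)=o(n)$,
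the first part follows.

For the second part, let $S=2^{c'\sqrt{n\log n}}$ and $k=\ceil{2\log S}$. The
circuit is an OR of at most $S+2n$ CNFs, each with at most $S\le2^{k/2}$
clauses that are not single literals. Apply the first part to each of them. The
total expected time is $S^{O(1)}2^{n-cn\log k/k}$, and
$cn\log k/k\ge\frac c{5c'}\sqrt{n\log n}$ for large $n$. A sufficiently small
$c'$ gives the claim.
\end{proof}

\section{Consequences and limits of the expansion}
\label{sec:limits}
We prove Theorem~\ref{thm:limit} with a random CNF. The parity of the number of
violated clauses is constant on its satisfying assignments, but has much
smaller correlation with every member of a fixed small family.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Put $s=n/600$, and let $t$ be the least even integer with $t\ge2^{k/40}$. For
large $k_0$,
\begin{equation}
t(3/4)^k\le1/20,\qquad t^2\le e^{n/16},\qquad|\mathcal D|\le e^{st/10}.
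\label{eq:t}
\end{equation}
For each $k$-set $U\subseteq[n]$ and each $a\in\bits^U$, draw an independent
Poisson variable $X_{U,a}$ of mean $s/\binom nk$. Define
\[
V(x)=\sum_UX_{U,x|_U},\qquad H(x)=\ind[V(x)=0],\qquad g(x)=(-1)^{V(x)}.
\]
Then $H$ is a width-$k$ CNF and $gH=H$. The density $\mu$ of $H$ lies in
$[0,1]$ and has expectation $e^{-s}$. Hence $\mu\ge e^{-s}/2$ with probability
at least $e^{-s}/2$.

For points $x_1,\ldots,x_t$, let $u$ be the number of patterns that occur an
odd number of times among $x_1|_U,\ldots,x_t|_U$, averaged over $U$. A Poisson
variable $X$ satisfies $\E(-1)^X=e^{-2\E X}$, so
$\E_g\prod_ig(x_i)=e^{-2su}$. For any $G\in\mathcal D$ it follows that
\begin{equation}
\E_g\bigl(\E_x[gG]\bigr)^t\le\E_{x_1,\ldots,x_t}\,e^{-2su},
\label{eq:poisson}
\end{equation}
where the points are independent and uniform.

Join two indices if their points are at Hamming distance at most $n/4$. For an
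isolated index $i$ and a random $U$, the pattern $x_i|_U$ is unique with
probability at least $1-t(3/4)^k\ge0.95$. If at least $0.9t$ indices are
isolated, then $u\ge0.85t$. Otherwise the graph contains a forest with
$r=\ceil{t/20}$ edges. The differences along the edges of a fixed forest are
independent and uniform, and each has weight at most $n/4$ with probability at
most $e^{-n/8}$ by Hoeffding's inequality. The second case therefore has
probability at most
\[
(t^2e^{-n/8})^r\le e^{-nt/320}\le e^{-1.7st}.
\]
So the right side of Eqn.~\eqref{eq:poisson} is at most $2e^{-1.7st}$.

By Markov's inequality and Eqn.~\eqref{eq:t}, some $G\in\mathcal D$ has
$|\E[gG]|>e^{-1.5s}$ with probability at most $2e^{-st/10}<e^{-s}/2$. Fix an
outcome in which this does not happen and $\mu\ge e^{-s}/2$. Any identity
$H=\sum_Gc_GG$ then gives
\[
e^{-s}/2\le\E[gH]\le e^{-1.5s}\sum_G|c_G|.
\]
Thus $\sum_G|c_G|\ge e^{n/1200}/2>2^{n/1000}$ for large $n$.
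\end{proof}

\paragraph{The number of clauses.}
By Eqn.~\eqref{eq:term-count}, literals together with $Mn$ clauses of width at
most $k$ define at most $3^n(2n+1)^{kMn}$ nonzero conjunctions. Signed
sparsification with $\eps\le1/1000$ therefore needs
$M=\Omega(2^{k/50}/(k\log n))$. Once $k$ exceeds a large constant times
$\log\log n$, the density $2^{\Theta(k)}$ in Theorem~\ref{thm:sparse} is
optimal up to the constant in the exponent.

\paragraph{The order of the lower bound.}
The error term in Lemma~\ref{lem:weil} permits a union bound over at most
$2^{O(n)}$ tests. Suppose a family of that size represents all width-$b$ CNFs
on $m$ variables with coefficient sum at most $2^{m/1000}$.
Theorem~\ref{thm:limit} forces $b=O(\log n)$, and $b$ is the factor by which
this method improves on $n$ in H\aa stad's bound. This limits the
decomposition argument only. It is not an upper bound on the circuit size of
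any function.

\paragraph{What remains open.}
We do not know an explicit depth-three lower bound of
$2^{\omega(\sqrt{n\log n})}$, and we do not improve the correlation bound
of~\cite{LZ26}. We also do not know whether Theorem~\ref{thm:sparse} holds with
a union of pieces in place of a signed sum.

\appendix
\section{Shorter point lists}
\label{app:lists}
For a list $A$ of points in $\bits^m$, let $\cl_b(A)$ be the set of points that
agree, on each set of at most $b$ coordinates, with some member of $A$. Let
$h_2$ be the binary entropy function. Li and Zhong~\cite[Theorem 2.1]{LZ26}
prove the following statement with $2^{Cb}$ in place of $(6C)^b$. For
$2^{\eps m}$ pieces, the change reduces this factor from
$2^{O(b\eps^{-1}\log\eps^{-1})}$ to $2^{O(b\log\eps^{-1})}$.

\begin{theorem}
\label{thm:lists}
Let $m,b\ge1$ and $C\ge2$. Every width-$b$ CNF on $m$ variables is a disjoint
union of at most $2^{(h_2(1/C)+1/C)m}$ sets $\cl_b(A)$, where each $A$ is a
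list of at most
\[
L=\ceil{(6C)^b\bigl(b\ln(2m+1)+1\bigr)}
\]
satisfying assignments.
\end{theorem}

The proof keeps their branching scheme. It replaces the uniform distribution on
solutions by a hard-core distribution on partial assignments, as in the
container algorithm of Campos and Samotij~\cite{CS24}.

\begin{proof}
Assume that the CNF is satisfiable, and put $\theta=1/(3C)$. A state is a pair
$(\sigma,S)$, where $S$ is a nonempty set defined by a width-$b$ CNF and all
its points extend the partial assignment $\sigma$. Start with the empty
$\sigma$ and the given CNF. For a state, let
\[
Z=\sum_\tau\theta^{|\tau|},
\]
where $\tau$ ranges over the partial assignments that avoid the domain of
$\sigma$ and agree with some point of $S$. Draw $\tau$ with probability
$\theta^{|\tau|}/Z$, and let $P(\pi)$ be the probability that $\tau$ extends
$\pi$. We always have $1\le Z\le(1+2\theta)^m\le2^{m/C}$.

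If some $\pi$ with $|\pi|\le b$ satisfies $0<P(\pi)<(\theta/2)^{|\pi|}$, split
$S$ according to whether a point extends $\pi$. The first child has partial
assignment $\sigma\cup\pi$. The second keeps $\sigma$, and is discarded if
empty. Both are width-$b$ CNFs. The first child enlarges $\sigma$ and the
second shrinks $S$, so the process ends.

In the first child, $Z$ becomes $ZP(\pi)\theta^{-|\pi|}<2^{-|\pi|}Z$. In the
second it does not increase. Thus $|\sigma|\le m/C$ at every leaf. Two leaves
separated by a split on $\pi$ have different $\sigma$: in one leaf $\sigma$
extends $\pi$, while no point of the other extends $\pi$. The number of leaves
is therefore at most
$\sum_{j\le m/C}2^j\binom mj\le2^{(h_2(1/C)+1/C)m}$.

At a leaf $(\sigma,S)$, each pattern on at most $b$ coordinates outside the
domain of $\sigma$ that occurs in $S$ has $P(\pi)\ge(6C)^{-b}$. There are at
most $(2m+1)^b$ such patterns. Hence $L$ independent samples $\tau$ miss one of
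them with probability at most $(2m+1)^b\exp(-L(6C)^{-b})<1$. Choose samples
that miss none, and extend each to a point of $S$. The resulting list $A$ shows
every pattern of $S$ on at most $b$ coordinates, so $S\subseteq\cl_b(A)$. A
point outside $S$ falsifies a clause of width at most $b$ that all members of
$A$ satisfy, so $\cl_b(A)\subseteq S$.
\end{proof}

\end{document}
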